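\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title[A first moment in a single weight]
{The first moment of $\GL(3)\times\GL(2)$ $L$-functions in a single weight}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Let $f$ be any Hecke eigenform of large weight $k$, and let $\kappa-k$ be
  bounded. We prove an asymptotic formula for the harmonic average of
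  $L(1/2,\sym^2f\times g)$ over the eigenforms $g$ of weight $2\kappa$.
  Blomer, Khan, and Young bounded this average by $O(k^\varepsilon)$ and asked
  for a lower bound. When the root number is $-1$ we evaluate the average of the
  central derivatives instead. All results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Many questions on the size of automorphic forms lead to averages of central
$L$-values over small families.
Let $\Gamma=\SL_2(\mathbb Z)$ act on the upper half plane $\mathbb H$, and let
$H_k$ be the set of normalized Hecke eigenforms in the space of cusp forms of
even weight $k$ for $\Gamma$. To $f\in H_k$ we attach the probability measure
$\mu_f$ on $\Gamma\backslash\mathbb H$ proportional to
$y^k|f(z)|^2\,\dd x\,\dd y/y^2$.

Let $f\in H_k$ and $g\in H_{2\kappa}$. The degree six $L$-function
$L(s,\sym^2f\times g)$ has root number
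\[
  \eta=\eta(k,\kappa)=
  \begin{cases}
    (-1)^\kappa, & \text{if } \kappa\geq k,\\
    (-1)^{\kappa+1}, & \text{if } \kappa<k,
  \end{cases}
\]
and its central value is nonnegative by a theorem of Lapid \cite{Lapid}.
We are concerned with the harmonic average
\begin{equation}\label{eqn:M}
  \mathcal M(s)=\mathcal M_{f,\kappa}(s):=\frac{2\pi^2}{2\kappa-1}
  \sum_{g\in H_{2\kappa}}\frac{L(s,\sym^2f\times g)}{L(1,\sym^2g)}
\end{equation}
when $\kappa-k$ is bounded. The family has about $k/6$ members, and their
conductors have size $k^4$.

In 2013, Blomer, Khan, and Young \cite[Theorem 1.4]{BKY} proved that
\begin{equation}\label{eqn:BKY}
  \mathcal M(1/2)\ll_{C,\varepsilon}k^\varepsilon,\qquad |\kappa-k|\leq C.
\end{equation}
This estimate is the main input for their bounds on the $L^4$-norm of $f$ and on
its restriction to the vertical geodesic. Later in the introduction of
\cite{BKY} they raised the problem of proving a lower bound in \eqref{eqn:BKY}.

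More is known if the family is enlarged. For $\kappa=k-1$, Liu and Young
\cite{LY} found an asymptotic formula for a weighted version of
$\mathcal M(1/2)$ on average over both $f$ and $k$, and the average over $k$ was
removed in \cite{BKY}. Li \cite{Li} treated a fixed self-dual $\GL(3)$ form and a
spectral window whose length is a power of the spectral parameter. In the level
aspect, Nelson \cite{Nelson} reduced the analogous moment to the
equidistribution of the mass of $f$ against Eisenstein series.

\medskip

Here we solve the problem of Blomer, Khan, and Young for every $f$ and in the
full range of \eqref{eqn:BKY}, by proving an asymptotic formula.

\subsection{The first moment}

If $\eta=-1$ then $\mathcal M(1/2)=0$. In the other case we have the following
result.

\begin{theorem}\label{thm:main}
  Fix $C\geq0$. Let $f\in H_k$, and let $\kappa$ be an integer with
  $|\kappa-k|\leq C$ and $\eta=1$. Then
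  \[
    \mathcal M(1/2)=(2+o(1))\,L(1,\sym^2f)
  \]
  as $k\to\infty$, uniformly in $f$ and $\kappa$. In particular,
  $\mathcal M(1/2)\gg1/\log k$ for large $k$. We also have
  \[
    \mathcal M(1/2)=2L(1,\sym^2f)+O_{C,\varepsilon}\big((\log k)^{-1+\varepsilon}\big).
  \]
\end{theorem}

\begin{remark}
  The second formula does not imply the first, since $L(1,\sym^2f)$ is only
  known to be $\gg1/\log k$. We do not obtain a power saving. By Theorem
  \ref{thm:rec} below, one would follow from a subconvexity bound for
  $L(1/2+it,\sym^2f)$ in the weight aspect, and the Lindel\"of hypothesis would
  give the error term $O(k^{-1/2+\varepsilon})$.
\end{remark}

The case $\kappa=k$ is the one that occurs in the $L^4$-norm problem. There the
moment has a closed form. Put
\[
  \Theta(z):=\sum_{c,d\in\mathbb Z}\exp\left(-\frac{\pi|cz+d|^2}{y}\right),
  \qquad z=x+iy\in\mathbb H .
\]

\begin{theorem}\label{thm:theta}
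  Let $\kappa=k\geq100$ and $f\in H_k$. Then
  \[
    \mathcal M(1/2)=L(1,\sym^2f)\int_{\Gamma\backslash\mathbb H}\Theta\,\dd\mu_f .
  \]
\end{theorem}

Montgomery \cite{Montgomery} showed that the minimum of $\Theta$ is
$\Theta(e^{\pi i/3})=1.1595\ldots$. Hence Theorem \ref{thm:theta} gives the
explicit bound $\mathcal M(1/2)\geq1.1595\,L(1,\sym^2f)$.

\subsection{Central derivatives and nonvanishing}

For root number $-1$ we prove the following theorem.

\begin{theorem}\label{thm:derivative}
  Fix $C\geq0$. Let $k$ be sufficiently large and $f\in H_k$, and let $\kappa$
  be an integer with $|\kappa-k|\leq C$ and $\eta=-1$. Then
  \[
    \mathcal M'(1/2)=4L(1,\sym^2f)\left(\log k+\frac{L'}{L}(1,\sym^2f)
    +O_{C,\varepsilon}\big((\log k)^\varepsilon\big)\right).
  \]
  The right-hand side is at least $(1-o(1))L(1,\sym^2f)\log k$.
\end{theorem}

Theorems \ref{thm:main} and \ref{thm:derivative} immediately give a
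nonvanishing result for either sign.

\begin{corollary}\label{cor:nonvanishing}
  Let $k$ be sufficiently large in terms of $C$. For every $f\in H_k$ and every
  $\kappa$ with $|\kappa-k|\leq C$, there is some $g\in H_{2\kappa}$ such that
  the order of $L(s,\sym^2f\times g)$ at $s=1/2$ is exactly $(1-\eta)/2$.
\end{corollary}

\subsection{An application to Saito--Kurokawa lifts}

Let $\kappa=k-1$ and $g\in H_{2\kappa}$. Restrict the Saito--Kurokawa lift of $g$
to $\mathbb H\times\mathbb H$, and let $P(f,g)$ be the square of the norm of its
projection onto $f\times f$. As in \cite{LY} and \cite[\S1]{BKY}, we use
probability measures and give the lift norm one. Ichino's formula \cite{Ichino}
then reads
\begin{equation}\label{eqn:Ichino}
  P(f,g)=\frac{4\pi^2}{5\kappa}\cdot
  \frac{L(1/2,\sym^2f\times g)}{L(3/2,g)L(1,\sym^2g)}.
\end{equation}

\begin{corollary}\label{cor:SK}
  Uniformly for $f\in H_k$, as $k\to\infty$, we have
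  \[
    \sum_{g\in H_{2k-2}}L(3/2,g)P(f,g)\sim\frac85L(1,\sym^2f)
    \quad\text{and}\quad
    \sum_{g\in H_{2k-2}}P(f,g)\asymp L(1,\sym^2f).
  \]
\end{corollary}

\begin{remark}
  These projections were the motivation for the question in \cite{BKY}. The bare
  fact that they do not all vanish can also be read off from the structure of
  Jacobi forms of index one \cite[\S3]{EZ}. Similarly, the case $\kappa=k$ of
  Corollary \ref{cor:nonvanishing} follows from Watson's formula and $f^2\neq0$.
  In these two cases the new information is the size of the moment.
\end{remark}

\subsection{A reciprocity formula}

Theorems \ref{thm:main} and \ref{thm:derivative} rest on two further results.
The first one relates $\mathcal M(s)$ to a short integral of $L$-functions of
degree four.

\begin{theorem}\label{thm:rec}
  Let $k,\kappa\geq100$ with $|\kappa-k|\leq C$, and let $f\in H_k$. In the disc
  $|s-1/2|<1/10$ we have
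  \[
    \mathcal M(s)=L(2s,\sym^2f)+k^{2-4s}\omega(s)L(2-2s,\sym^2f)
    +k^{1-2s}\mathcal R(s),
  \]
  where $\omega$ and $\mathcal R$ are holomorphic, $\omega(1/2)=\eta$,
  $\omega(s)\ll_C1$, and
  \[
    \mathcal R(s)\ll_Ck^{-1/2}\int_{\mathbb R}
    \frac{|L(1/2+it,\sym^2f)\,\zeta(2s-1/2-it)|}{(1+|t|)^{50}}\,\dd t .
  \]
\end{theorem}

The underlying identity \eqref{eqn:exact} is of the type discovered by Motohashi
\cite{Motohashi}. For spherical $\GL(3)$ cusp forms such identities were proved by
Kwan \cite{Kwan} and by Humphries and Khan \cite{HK}, and we handle the
arithmetic sums in the manner of \cite{HK}. The observation that the Bessel
function cancels most of the Voronoi kernel when $\kappa$ is near $k$ is due to
\cite{BKY}. Since we use no approximate functional equation, this cancellation is
exact: at $s=1/2$ the gamma factors involving $k$ or $\kappa$ combine into a
rational function.

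The second result compares the dual integral with the main term.

\begin{theorem}\label{thm:Eis}
  Uniformly for $f\in H_k$, as $k\to\infty$, we have
  \[
    \int_{\mathbb R}\frac{|L(1/2+it,\sym^2f)\,\zeta(1/2+it)|}{(1+|t|)^{50}}\,\dd t
    =o\big(k^{1/2}L(1,\sym^2f)\big).
  \]
\end{theorem}

We deduce this from the mass equidistribution theorem of Holowinsky and
Soundararajan \cite{HS} and a bound for the mass of $f$ in the cusp. The principle
that this first moment is controlled by a theta function, and hence by Eisenstein
series, is due to Nelson \cite{Nelson}, who arrived at it through period
integrals on the metaplectic group. Theorem \ref{thm:theta} is an exact form of
that principle in the weight aspect.

\subsection{Plan for this paper}

Section \ref{sec:prelim} collects standard formulas and estimates an integral
transform. In \S\ref{sec:moment} we derive Theorems \ref{thm:main} and
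\ref{thm:derivative} and Corollary \ref{cor:SK} from Theorems \ref{thm:rec} and
\ref{thm:Eis}. These two theorems and Theorem \ref{thm:theta} are proved in
\S\ref{sec:rec}.

\medskip
\textbf{Notation.}
We write $e(x)=e^{2\pi ix}$ and $\sigma=\Re(s)$. The letter $\varepsilon$ stands
for any fixed positive number. The symbol $\int_{(b)}$ means integration along
the vertical line with real part $b$, and
$\tilde\psi(v)=\int_0^\infty\psi(x)x^{v-1}\dd x$ is the Mellin transform of
$\psi$. We abbreviate $\int\psi\,\dd\mu_f$ to $\mu_f(\psi)$.

\section{Preliminaries}\label{sec:prelim}

\subsection{$L$-functions}

Let $\lambda_f(n)$ be the Hecke eigenvalues of $f\in H_k$, so that
$|\lambda_f(n)|\leq\tau(n)$ by Deligne's theorem. The coefficients $A(m,n)$ of the
$\GL(3)$ cusp form $\sym^2f$ satisfy $A(m,n)=A(n,m)\ll(mn)^\varepsilon$. For
$\sigma>1$ we have
\[
  L(s,\sym^2f)=\sum_{n\geq1}\frac{A(n,1)}{n^s},\qquad
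  L(s,\sym^2f\times g)=\sum_{m,n\geq1}\frac{A(m,n)\lambda_g(n)}{(m^2n)^s},
\]
and
\begin{equation}\label{eqn:RSseries}
  \zeta(s)L(s,\sym^2f)=\zeta(2s)\sum_{n\geq1}\frac{\lambda_f(n)^2}{n^s}.
\end{equation}
The functions $L(s,\sym^2f)$ and $L(s,\sym^2f\times g)$ are entire, and
\[
  \Lambda(s):=\pi^{-s/2}\Gamma\Big(\frac{s+1}2\Big)(2\pi)^{-s}\Gamma(s+k-1)L(s,\sym^2f)
  =\Lambda(1-s).
\]
In particular,
\begin{equation}\label{eqn:L0}
  L(0,\sym^2f)=\frac{k-1}{2\pi^2}L(1,\sym^2f).
\end{equation}
We will use the weak subconvexity bound of Soundararajan \cite{Sound},
\begin{equation}\label{eqn:weak}
  L(1/2+it,\sym^2f)\ll_\varepsilon\frac{k^{1/2}(1+|t|)^{3/4}}{(\log k)^{1-\varepsilon}},
  \qquad t\in\mathbb R .
\end{equation}
By Goldfeld, Hoffstein, and Lieman \cite[Appendix]{HL} (see also
\cite[\S5.12]{IK}), there is an absolute constant $c_0>0$ such that
\begin{equation}\label{eqn:GHL}
  L(\beta,\sym^2f)>0\qquad\text{for real }\beta\geq1-c_0/\log k.
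\end{equation}

\subsection{The Petersson and Voronoi formulas}

As usual, $S(m,n;c)$ denotes the Kloosterman sum.

\begin{lemma}\label{lem:Petersson}
  For $\kappa\geq6$ and $n\geq1$ we have
  \[
    \frac{2\pi^2}{2\kappa-1}\sum_{g\in H_{2\kappa}}\frac{\lambda_g(n)}{L(1,\sym^2g)}
    =\delta_{n,1}+2\pi(-1)^\kappa\sum_{c\geq1}\frac{S(n,1;c)}{c}
    J_{2\kappa-1}\Big(\frac{4\pi\sqrt n}{c}\Big).
  \]
\end{lemma}

\begin{proof}
  See \cite[Proposition 14.5]{IK}, and \cite[\S2.1]{BKY} for the normalization.
\end{proof}

\begin{lemma}\label{lem:Voronoi}
  Let $m,c\geq1$ and $d\bar d\equiv1\pmod c$. The series
  $D(v)=\sum_{n\geq1}A(m,n)e(n\bar d/c)n^{-v}$ extends to an entire function of
  polynomial growth in vertical strips. For $\Re(v)<0$ we have
  \[
    D(v)=c\sum_\pm G^\pm(v)\sum_{n_1\mid cm}\sum_{n_2\geq1}\frac{A(n_2,n_1)}{n_1n_2}
    S\Big(md,\pm n_2;\frac{cm}{n_1}\Big)\Big(\frac{n_2n_1^2}{c^3m}\Big)^{v},
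  \]
  where
  \[
    G^\pm(v)=(2\pi)^{3v-2}\frac{\Gamma(k-v)}{\Gamma(k-1+v)}\Gamma(1-v)e^{\mp i\pi v/2}.
  \]
\end{lemma}

\begin{proof}
  This is the Dirichlet series form of \cite[Theorem 1.18]{MS}. The gamma factors
  for $\sym^2f$ are written out in \cite[\S2.2]{BKY}. The duplication and
  reflection formulas bring them to the shape above.
\end{proof}

\subsection{Fourier coefficients}

We need a bound for short sums of $\lambda_f(n)^2$ which keeps the factor
$L(1,\sym^2f)$.

\begin{lemma}\label{lem:short}
  Let $k$ be large and $f\in H_k$. For $1\leq N\leq k$ we have
  \[
    \sum_{n\leq N}\lambda_f(n)^2\ll\frac{N\log k}{\log 2N}L(1,\sym^2f).
  \]
  In particular, $L(1,\sym^2f)\gg1/\log k$.
\end{lemma}

\begin{proof}
  We first use the argument of \cite[Proposition 1.1]{HL}. Let $b(n)$ be the
  coefficients of \eqref{eqn:RSseries}, so that $b(n)\geq\lambda_f(n)^2$. Put
  $\beta=1-c_0/\log k$ and $X=k^{10}$. Mellin inversion, a shift to the critical
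  line, and \eqref{eqn:weak} give
  \[
    \sum_{n\geq1}\frac{b(n)}{n^\beta}e^{-n/X}
    =L(1,\sym^2f)\Gamma(1-\beta)X^{1-\beta}+\zeta(\beta)L(\beta,\sym^2f)+O(1/k).
  \]
  The second term on the right is negative by \eqref{eqn:GHL}. The left-hand side
  is at least $e^{-1}$, so it absorbs the error term. Hence
  \[
    \sum_{n\leq k}\frac{\lambda_f(n)^2}{n}\ll L(1,\sym^2f)\log k .
  \]
  The function $\lambda_f(n)^2$ is multiplicative and lies between $0$ and
  $\tau(n)^2$. Therefore \cite[Theorem 01]{HT} gives
  \[
    \sum_{n\leq N}\lambda_f(n)^2\ll\frac{N}{\log2N}\sum_{n\leq N}\frac{\lambda_f(n)^2}{n}
  \]
  with an absolute constant. This proves the first claim, and the second is the
  case $N=1$.
\end{proof}

\subsection{An integral transform}\label{subsec:transform}

In this subsection $k,\kappa\geq100$ and $|\kappa-k|\leq C$, and $s$ lies in the
rectangle
\[
  \mathcal D:=\{s: 2/5\leq\sigma\leq3,\ |\Im(s)|\leq1/10\}.
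\]
Define
\begin{equation}\label{eqn:a}
  a_s(v):=(2\pi)^{2s-1}\frac{\Gamma(\kappa-\frac12-s+v)}{\Gamma(k-1+v)}\cdot
  \frac{\Gamma(k-v)}{\Gamma(\kappa+\frac12+s-v)} .
\end{equation}
For $|\Re(v)|\leq60$, all four arguments have real part at least $30$ and modulus
$\asymp_Ck+|v|$. In each quotient the two arguments differ by $O_C(1)$. By
Stirling's formula, $a_s(v)\ll_C(k+|v|)^{-2\sigma}$, and for $m\geq1$ the $m$-th
derivative of $\log a_s(v)$ is $O_{C,m}((k+|v|)^{-m})$. Thus
\begin{equation}\label{eqn:symbol}
  a_s^{(m)}(v)\ll_{C,m}(k+|v|)^{-2\sigma-m},\qquad |\Re(v)|\leq60,\quad m\geq0 .
\end{equation}
In particular, $a_s$ is square integrable on every vertical line in this strip.
Let $\varphi_s$ be its inverse Mellin transform, which does not depend on the
line. We set $\varphi_s(y)=0$ for $y\leq0$, and
\[
  h_s(t):=\varphi_s(1+t)-\varphi_s(1-t),\qquad
  B_s(w):=\int_0^\infty h_s(t)t^{-w}\,\dd t .
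\]

\begin{lemma}\label{lem:B}
  The function $B_s(w)$ has the following properties.
  \begin{enumerate}
    \item It is holomorphic for $s$ in the interior of $\mathcal D$ and
    $-1<\Re(w)<3/4$. For $s\in\mathcal D$ and $|\Re(w)|\leq1/2$ we have
    \[
      B_s(w)\ll_Ck^{\Re(w)-2\sigma}(1+|w|)^{-50}.
    \]
    \item If $2\leq s\leq3$, then it is holomorphic for $-1<\Re(w)<2$, and
    $B_s(w)\ll_{k,\kappa}(1+|w|)^{-50}$ for $-1/2\leq\Re(w)\leq3/2$.
    \item We have $(-1)^\kappa B_{1/2}(0)=\eta/(k-1)$. If $\kappa=k$, then
    \[
      B_{1/2}(w)=\frac{\Gamma(1-w)\Gamma(k-1+w)}{\Gamma(k)} .
    \]
  \end{enumerate}
\end{lemma}

\begin{proof}
  Put $\Phi(u)=\varphi_s(e^u)$. For $j\geq0$ and $|b|\leq60$ we have, in the sense
  of distributions,
  \[
    u^j\Phi^{(j)}(u)=\frac1{2\pi i}\int_{(b)}
    \frac{\dd^j}{\dd v^j}\big((-v)^ja_s(v)\big)e^{-uv}\,\dd v .
  \]
  The function in front of $e^{-uv}$ again satisfies \eqref{eqn:symbol}. Take
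  $b=\pm60$ according to the sign of $u$. Split the integral smoothly into the
  piece $|\Im(v)|\ll R=k$ and the pieces $|\Im(v)|\asymp R$ with $R=2k,4k,\ldots$.
  By the trivial estimate, or by two integrations by parts, each piece is
  \[
    \ll_{C,j}e^{-60|u|}R^{1-2\sigma}\min\{1,(R|u|)^{-2}\}.
  \]
  The minimum is at most $(R|u|)^{-1/4}$ and at most $(R|u|)^{-2}$. Since
  $1-2\sigma\leq1/5<1/4$, both bounds are summable over $R$. Hence $\Phi$ is
  smooth for $u\neq0$ and holomorphic in $s$, and
  \begin{equation}\label{eqn:Phi}
    u^j\Phi^{(j)}(u)\ll_{C,j}k^{1-2\sigma}e^{-60|u|}
    \min\{(k|u|)^{-1/4},(k|u|)^{-2}\}.
  \end{equation}

  For $y=e^u$ we have $(y-1)\partial_y=(1-e^{-u})\partial_u$. The $m$-th power of
  this operator is a linear combination of the operators $u^j\partial_u^j$ with
  $j\leq m$, and the coefficients are $O_m(1+y^{-m})$. It follows that
  $\varphi_s$ is of class $C^{50}$ across $y=0$, and that
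  \begin{equation}\label{eqn:h}
    (t\partial_t)^mh_s(t)\ll_Ck^{1-2\sigma}\min\{(kt)^{-1/4},(kt)^{-2}\},
    \qquad t>0,\quad0\leq m\leq50 .
  \end{equation}
  This gives the holomorphy in (1). Integration by parts gives
  \begin{equation}\label{eqn:parts}
    (w-1)^mB_s(w)=\int_0^\infty(t\partial_t)^mh_s(t)\,t^{-w}\,\dd t ,
  \end{equation}
  and the bound in (1) follows from \eqref{eqn:h} with $m=50$.

  Now let $2\leq s\leq3$ and $j\geq1$. By \eqref{eqn:symbol}, the $(j-1)$-th
  derivative of $v^ja_s(v)$ is integrable on the imaginary axis. So $\Phi$ is of
  class $C^1$ on $\mathbb R$, and $u^{j-1}\Phi^{(j)}(u)\ll_{k,\kappa,j}1$. Hence
  $(t\partial_t)^mh_s(t)\ll_{k,\kappa}t$ for $t\leq1/2$ and $0\leq m\leq50$.
  Together with \eqref{eqn:h}, and \eqref{eqn:parts} for $m=0$ and $m=50$, this
  proves (2).

  Finally, let $s=1/2$ and write $(x)_j=x(x+1)\cdots(x+j-1)$. Then
  \[
    a_{1/2}(v)=
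    \begin{cases}
      (k-1+v)_j/(k-v)_{j+1}, & \text{if } \kappa=k+j,\ j\geq0,\\[1mm]
      (\kappa+1-v)_j/(\kappa-1+v)_{j+1}, & \text{if } \kappa=k-1-j,\ j\geq0 .
    \end{cases}
  \]
  In the first case $a_{1/2}(v)$ is a linear combination of the fractions
  $1/(n-v)$ with $k\leq n\leq\kappa$. These are the Mellin transforms of
  $y^{-n}\mathbf 1_{y>1}$, so $\varphi_{1/2}$ vanishes for $y<1$. In the second
  case the partial fractions $1/(n+v)$ are the Mellin transforms of
  $y^{n}\mathbf 1_{0<y<1}$, so $\varphi_{1/2}$ vanishes for $y>1$. Therefore
  \[
    B_{1/2}(0)=\pm\int_0^\infty\varphi_{1/2}(y)\,\dd y=\pm a_{1/2}(1)=\pm\frac1{k-1},
  \]
  with the upper sign if $\kappa\geq k$ and the lower sign if $\kappa<k$. This is
  the first claim in (3). If $\kappa=k$, then $h_{1/2}(t)=(1+t)^{-k}$, and
  $B_{1/2}(w)$ is a beta integral.
\end{proof}

\section{The first moment}\label{sec:moment}

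In this section we assume Theorems \ref{thm:rec} and \ref{thm:Eis}. For
$|s-1/2|<1/10$ we have $\zeta(2s-1/2-it)\ll1+|t|$. Hence \eqref{eqn:weak} gives
\begin{equation}\label{eqn:R}
  \mathcal R(s)\ll_{C,\varepsilon}(\log k)^{-1+\varepsilon},\qquad|s-1/2|<1/10 .
\end{equation}

\subsection{Central values}

Let $\eta=1$. By Theorem \ref{thm:rec},
\[
  \mathcal M(1/2)=2L(1,\sym^2f)+\mathcal R(1/2).
\]
Since $|\zeta(1/2-it)|=|\zeta(1/2+it)|$, Theorem \ref{thm:Eis} shows that
$\mathcal R(1/2)=o(L(1,\sym^2f))$. This, Lemma \ref{lem:short}, and
\eqref{eqn:R} prove Theorem \ref{thm:main}.

\subsection{Central derivatives}

Let $\eta=-1$. Then $\mathcal M(1/2)=0$, and the two main terms in Theorem
\ref{thm:rec} cancel at $s=1/2$. Hence $\mathcal R(1/2)=0$, and differentiation
gives
\[
  \mathcal M'(1/2)=4L'(1,\sym^2f)+\big(4\log k+\omega'(1/2)\big)L(1,\sym^2f)
  +\mathcal R'(1/2).
\]
By Cauchy's estimate, \eqref{eqn:R}, and Lemma \ref{lem:short}, we have
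$\omega'(1/2)\ll_C1$ and
\[
  \mathcal R'(1/2)\ll_{C,\varepsilon}(\log k)^{-1+\varepsilon}
  \ll(\log k)^\varepsilon L(1,\sym^2f).
\]
This proves the formula in Theorem \ref{thm:derivative}.

It remains to bound the main term from below. Let $\rho=\beta+i\gamma$ run over
the zeros of $\Lambda(s)$. They satisfy $0<\beta<1$ and are permuted by
$\rho\mapsto1-\bar\rho$. For real $s\geq1$ the Hadamard factorization gives
$(\Lambda'/\Lambda)(s)=\sum_\rho\Re\frac1{s-\rho}$; see \cite[Theorem 5.6]{IK}.
Thus
\begin{align*}
  \frac{\Lambda'}{\Lambda}(1)
  &=\frac12\sum_\rho\Big(\frac{1-\beta}{(1-\beta)^2+\gamma^2}
   +\frac{\beta}{\beta^2+\gamma^2}\Big)
  \geq\frac12\sum_\rho\frac1{1+\gamma^2}\\
  &\geq\frac14\sum_\rho\frac{2-\beta}{(2-\beta)^2+\gamma^2}
  =\frac14\frac{\Lambda'}{\Lambda}(2)=\frac14\log k+O(1).
\end{align*}
The left-hand side equals $\log k+(L'/L)(1,\sym^2f)+O(1)$, so Theorem
\ref{thm:derivative} follows.

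\subsection{An application to Saito--Kurokawa lifts}

For $\kappa=k-1$ we have $\eta=1$. By \eqref{eqn:M} and \eqref{eqn:Ichino},
\[
  \sum_{g\in H_{2\kappa}}L(3/2,g)P(f,g)=\frac{2(2\kappa-1)}{5\kappa}\mathcal M(1/2).
\]
We have $P(f,g)\geq0$, and $L(3/2,g)\asymp1$ by Deligne's bound. So Corollary
\ref{cor:SK} follows from Theorem \ref{thm:main}.

\section{Reciprocity and Eisenstein series}\label{sec:rec}

\subsection{The reciprocity formula}

Here we prove Theorem \ref{thm:rec}. Until \S\ref{subsubsec:cont} we take $s$
real with $2\leq s\leq3$.

\subsubsection{Applying the Petersson formula}

Put $\psi_s(x)=x^{-s}J_{2\kappa-1}(4\pi\sqrt x)$. We insert the Dirichlet series
in \eqref{eqn:M}, apply Lemma \ref{lem:Petersson}, and open the Kloosterman sum.
All sums converge absolutely, because $J_{2\kappa-1}(x)\ll\min\{1,x^2\}$. We get
\begin{equation}\label{eqn:M=D+O}
  \mathcal M(s)=L(2s,\sym^2f)+2\pi(-1)^\kappa\mathcal O(s),
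\end{equation}
where
\begin{equation}\label{eqn:O}
  \mathcal O(s):=\sum_{m,c\geq1}\frac1{(cm)^{2s}}
  \sum_{\substack{d\bmod c\\(d,c)=1}}e\Big(\frac dc\Big)\cdot
  \frac1c\sum_{n\geq1}A(m,n)e\Big(\frac{n\bar d}{c}\Big)\psi_s\Big(\frac n{c^2}\Big).
\end{equation}

\subsubsection{Applying the Voronoi formula}

The Mellin transform of the Bessel function gives
\[
  \tilde\psi_s(v)=(2\pi)^{2s-2v}
  \frac{\Gamma(\kappa-\frac12-s+v)}{\Gamma(\kappa+\frac12+s-v)}
  \ll_\kappa(1+|v|)^{2\Re(v)-2s-1}
\]
for $-1/2\leq\Re(v)\leq3/2$. The sum over $n$ in \eqref{eqn:O} is therefore equal
to
\[
  \frac1{2\pi i}\int_{(3/2)}D(v)\tilde\psi_s(v)c^{2v}\,\dd v .
\]
For fixed $k,m,c$ we have $D(v)\ll(1+|v|)^3$ on $\Re(v)=-1/2$, by Lemma
\ref{lem:Voronoi}. So the integrand is $O((1+|v|)^{-2})$ on both lines
$\Re(v)=-1/2$ and $\Re(v)=3/2$. By the Phragm\'en--Lindel\"of principle the same
bound holds between them. We move the contour to $\Re(v)=-1/2$ and apply Lemma
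\ref{lem:Voronoi}. This gives
\begin{multline*}
  \mathcal O(s)=\sum_\pm\sum_{m,c\geq1}\frac1{(cm)^{2s}}
  \sum_{n_1\mid cm}\sum_{n_2\geq1}\frac{A(n_2,n_1)}{n_1n_2}
  \Psi^\pm\Big(\frac{n_2n_1^2}{cm}\Big)\\
  \cdot\sum_{\substack{d\bmod c\\(d,c)=1}}e\Big(\frac dc\Big)
  S\Big(md,\pm n_2;\frac{cm}{n_1}\Big),
\end{multline*}
where, by \eqref{eqn:a},
\begin{align}
  \Psi^\pm(x)&:=\frac1{2\pi i}\int_{(-1/2)}\tilde\psi_s(v)G^\pm(v)x^v\,\dd v\nonumber\\
  &\phantom{:}=\frac x{2\pi i}\int_{(-1/2)}a_s(v)\Gamma(1-v)(2\pi x)^{v-1}
  e^{\mp i\pi v/2}\,\dd v .\label{eqn:Psi}
\end{align}
We have $\Psi^\pm(x)\ll_{k,\kappa}x^{-1/2}$. The terms with given $m$ and $c$ thus
contribute $O_{k,\kappa}((cm)^{5/2+\varepsilon-2s})$ in absolute value, and the
whole sum converges absolutely.

\subsubsection{The character sum}

We collect the terms with $cm=q$. As $c$ runs over the divisors of $q$ and $d$ over
the reduced residues modulo $c$, the number $r=md$ runs exactly once over the
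residues modulo $q$. Moreover, $e(d/c)=e(r/q)$. For $n_1\mid q$ we have
\[
  \sum_{r\bmod q}e\Big(\frac rq\Big)S\Big(r,\pm n_2;\frac q{n_1}\Big)
  =\sum_{\substack{x\bmod q/n_1\\(x,q/n_1)=1}}e\Big(\pm\frac{n_1n_2\bar x}{q}\Big)
  \sum_{r\bmod q}e\Big(\frac{r(1+n_1x)}q\Big).
\]
The inner sum vanishes unless $q\mid1+n_1x$, which forces $n_1=1$ and
$x\equiv-1\pmod q$. The total is then $q\,e(\mp n_2/q)$. Hence
\begin{equation}\label{eqn:O2}
  \mathcal O(s)=\sum_{q,n\geq1}\frac{A(n,1)}{q^{2s}}\Omega\Big(\frac nq\Big),
  \qquad\Omega(x):=\frac1x\sum_\pm e(\mp x)\Psi^\pm(x).
\end{equation}

\subsubsection{The weight function}

For $\Re(p)>0$, Mellin inversion gives
\[
  \int_0^\infty\varphi_s(y)e^{-py}\,\dd y
  =\frac1{2\pi i}\int_{(-1/2)}a_s(v)\Gamma(1-v)p^{v-1}\,\dd v .
\]
The function $\varphi_s$ is integrable by \eqref{eqn:Phi}. For fixed $|p|$ the
integrand on the right is $O((1+|v|)^{1-2s})$, uniformly for $|\arg p|\leq\pi/2$.
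We may therefore let $p\to\mp2\pi ix$. Comparing with \eqref{eqn:Psi}, we find
\[
  \frac{\Psi^\pm(x)}x=\mp i\int_0^\infty\varphi_s(y)e(\pm xy)\,\dd y .
\]
Consequently,
\[
  \Omega(x)=2\int_0^\infty\varphi_s(y)\sin(2\pi x(y-1))\,\dd y
  =2\int_0^\infty h_s(t)\sin(2\pi xt)\,\dd t .
\]
In the same way, Lemma \ref{lem:B}(2) allows us to let $p\to\mp2\pi ix$ in
\[
  \int_0^\infty h_s(t)e^{-pt}\,\dd t
  =\frac1{2\pi i}\int_{(3/2)}B_s(w)\Gamma(w)p^{-w}\,\dd w .
\]
We obtain
\[
  \Omega(x)=\frac1{2\pi i}\int_{(3/2)}\mathcal G(w)B_s(w)x^{-w}\,\dd w,
  \qquad\mathcal G(w):=2(2\pi)^{-w}\Gamma(w)\sin\frac{\pi w}2 .
\]
The function $\mathcal G$ is holomorphic for $\Re(w)>-1$, and $\mathcal G(0)=\pi$.
Inserting this in \eqref{eqn:O2}, we arrive at
\begin{equation}\label{eqn:O3}
  \mathcal O(s)=\frac1{2\pi i}\int_{(3/2)}
  L(w,\sym^2f)\zeta(2s-w)\mathcal G(w)B_s(w)\,\dd w .
\end{equation}

\subsubsection{Analytic continuation}\label{subsubsec:cont}

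For $s\in\mathcal D$, $-1/2\leq\Re(w)\leq3/2$, and $|\Im(w)|\geq1$, the product of
the first three factors in \eqref{eqn:O3} is $O_k(|w|^{5})$. So Lemma \ref{lem:B}
justifies the following two contour shifts.

We first move the line to $\Re(w)=-1/2$, and meet no pole. On this line
$\Re(2s-w)\geq13/10$ for all $s\in\mathcal D$. Hence the integral is holomorphic in
the interior of $\mathcal D$, and \eqref{eqn:M=D+O} continues to hold there.

Now let $|s-1/2|<1/10$, and move the line to $\Re(w)=1/2$. We cross the pole of
$\zeta(2s-w)$ at $w=2s-1$, where the residue is $-1$. This gives
\begin{multline}\label{eqn:exact}
  \mathcal M(s)=L(2s,\sym^2f)+2\pi(-1)^\kappa\mathcal G(2s-1)B_s(2s-1)L(2s-1,\sym^2f)\\
  +\frac{2\pi(-1)^\kappa}{2\pi i}\int_{(1/2)}
  L(w,\sym^2f)\zeta(2s-w)\mathcal G(w)B_s(w)\,\dd w .
\end{multline}

Denote the last term by $k^{1-2s}\mathcal R(s)$. On $\Re(w)=1/2$ we have
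$\mathcal G(w)\ll1$, so Lemma \ref{lem:B}(1) gives the bound for $\mathcal R(s)$
in Theorem \ref{thm:rec}.

By the functional equation and Stirling's formula,
$L(2s-1,\sym^2f)$ is the product of $L(2-2s,\sym^2f)$ and a holomorphic function
of size $O(k^{3-4\sigma})$. By Lemma \ref{lem:B}(1), $B_s(2s-1)\ll_Ck^{-1}$. So
the second term in \eqref{eqn:exact} has the form
$k^{2-4s}\omega(s)L(2-2s,\sym^2f)$, where $\omega$ is holomorphic and $O_C(1)$.
Finally, \eqref{eqn:L0} and Lemma \ref{lem:B}(3) give
\[
  \omega(1/2)=2\pi\cdot\pi\cdot\frac{\eta}{k-1}\cdot\frac{k-1}{2\pi^2}=\eta .
\]
Theorem \ref{thm:rec} is proved.

\subsection{The theta function}

We next prove Theorem \ref{thm:theta}. Let $E(z,w)$ be the Eisenstein series for
$\Gamma$, and put
\[
  \mathcal E_w(z):=\zeta(2w)E(z,w)
  =\frac12\sum_{(c,d)\neq(0,0)}\frac{y^w}{|cz+d|^{2w}},\qquad\Re(w)>1 .
\]
We lift $\mu_f$ to $\mathbb H$. For a measurable function $U\geq0$ on $(0,\infty)$,
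Parseval's identity and the formula for the norm of $f$ (see \cite[\S2.1]{BKY})
give
\begin{equation}\label{eqn:unfold}
  \int_{0\leq x\leq1}U(y)\,\dd\mu_f
  =\frac{2\pi^2}{\Gamma(k)L(1,\sym^2f)}\sum_{n\geq1}\lambda_f(n)^2
  \int_0^\infty U(y)(4\pi ny)^{k-1}e^{-4\pi ny}\frac{\dd y}y .
\end{equation}
Taking $U(y)=y^w$ and using \eqref{eqn:RSseries}, we get the Rankin--Selberg
identity
\begin{equation}\label{eqn:RS}
  \mu_f(\mathcal E_w)=\frac{2\pi^2}{(4\pi)^w}\cdot\frac{\Gamma(k-1+w)}{\Gamma(k)}
  \cdot\frac{\zeta(w)L(w,\sym^2f)}{L(1,\sym^2f)},
\end{equation}
first for real $w>1$ and then by meromorphic continuation.

Let $\kappa=k$. From $\zeta(1-w)=2(2\pi)^{-w}\Gamma(w)\cos(\pi w/2)\zeta(w)$ we
find
\[
  \zeta(1-w)\mathcal G(w)\Gamma(1-w)=(2\pi)^{1-2w}\Gamma(w)\zeta(w).
\]
Together with Lemma \ref{lem:B}(3) and \eqref{eqn:RS}, this turns the case $s=1/2$
of \eqref{eqn:exact} into
\[
  \frac{\mathcal M(1/2)}{L(1,\sym^2f)}
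  =2+\frac1{2\pi i}\int_{(1/2)}2\pi^{-w}\Gamma(w)\mu_f(\mathcal E_w)\,\dd w .
\]
By \eqref{eqn:RS}, the integrand decays exponentially and has residue $1$ at
$w=1$. Moving the line to $\Re(w)=2$, we see that the right-hand side equals
\[
  1+\frac1{2\pi i}\int_{(2)}2\pi^{-w}\Gamma(w)\mu_f(\mathcal E_w)\,\dd w
  =1+\mu_f(\Theta-1)=\mu_f(\Theta).
\]
Here we used $e^{-x}=\frac1{2\pi i}\int_{(2)}\Gamma(w)x^{-w}\dd w$ term by term.
This proves Theorem \ref{thm:theta}.

\subsection{The Eisenstein series contribution}

Finally, we prove Theorem \ref{thm:Eis}. We identify $\Gamma\backslash\mathbb H$
with the standard fundamental domain. The theorem of Holowinsky and Soundararajan
\cite{HS} states that
\begin{equation}\label{eqn:QUE}
  \mu_f(\psi)\longrightarrow
  \frac3\pi\int_{\Gamma\backslash\mathbb H}\psi(z)\frac{\dd x\,\dd y}{y^2}
  \qquad(k\to\infty),
\end{equation}
uniformly in $f\in H_k$, for each continuous function $\psi$ of compact support on
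$\Gamma\backslash\mathbb H$. Eisenstein series are unbounded, so we must first
control the cusp.

\subsubsection{The mass in the cusp}

We claim that
\begin{equation}\label{eqn:cusp}
  \mu_f(y^{3/4})\ll1 .
\end{equation}
It is enough to bound \eqref{eqn:unfold} for $U(y)=y^{3/4}\mathbf 1_{y\geq1}$. For
$\xi>0$ we have $\xi^{k-1}e^{-\xi}/\Gamma(k)\leq2^ke^{-\xi/2}$. Since
$L(1,\sym^2f)\gg1/\log k$, the terms with $n>k$ contribute $O(e^{-k})$. For
$n\leq k$ we extend the integral to $(0,\infty)$. By Lemma \ref{lem:short}, these
terms contribute
\[
  \ll\frac{\Gamma(k-1/4)}{\Gamma(k)L(1,\sym^2f)}\sum_{n\leq k}\frac{\lambda_f(n)^2}{n^{3/4}}
  \ll\frac{\log k}{k^{1/4}}\sum_{1\leq2^j\leq2k}\frac{2^{j/4}}{j+1}\ll1 .
\]
This proves \eqref{eqn:cusp}. It follows that
$\mu_f(y^{2/3}\mathbf 1_{y\geq Y})\ll Y^{-1/12}$ uniformly in $f$. Hence
\eqref{eqn:QUE} holds for every continuous $\psi$ with $\psi(z)\ll y^{2/3}$.

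\subsubsection{A bound for the Eisenstein series}

Let $w=1/2+it$ and $T=1+|t|$. We need the crude estimate
\begin{equation}\label{eqn:Ebound}
  \mathcal E_{1/2+it}(z)\ll T^2y^{2/3},\qquad y\geq\sqrt3/2 .
\end{equation}
The constant term of $\mathcal E_w$ is
\[
  \zeta(2w)y^w+\sqrt\pi\,\frac{\Gamma(w-1/2)}{\Gamma(w)}\zeta(2w-1)y^{1-w}.
\]
For $|t|\geq1/10$ this is $O(Ty^{1/2})$. The two poles at $w=1/2$ cancel, so for
$|w-1/2|\leq1/10$ it is $O(y^{3/5})$ by the maximum principle. The other Fourier
terms contribute
\[
  \ll y^{1/2}e^{\pi|t|/2}\sum_{n\geq1}\tau(n)|K_{it}(2\pi ny)| .
\]
In the integral $K_{it}(\xi)=\frac12\int_{\mathbb R}e^{-\xi\cosh u+i|t|u}\dd u$ we
move the path to $\Im(u)=\pi/2-1/T$. This gives
$K_{it}(\xi)\ll e^{-\pi|t|/2}K_0(\xi/(2T))$. So the last display is
$O(T^2y^{1/2})$, and \eqref{eqn:Ebound} follows.

\subsubsection{Completion of the proof}

The function $\mathcal E_{1/2+it}$ has mean zero on $\Gamma\backslash\mathbb H$.
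By \eqref{eqn:cusp}, \eqref{eqn:Ebound}, and the extended form of
\eqref{eqn:QUE}, we have
\[
  \max_{f\in H_k}|\mu_f(\mathcal E_{1/2+it})|\ll(1+|t|)^2,
\]
and the left-hand side tends to zero as $k\to\infty$ for each fixed $t$.

For $|t|\leq\sqrt k$, Stirling's formula gives
$|\Gamma(k-1/2+it)|\asymp k^{-1/2}\Gamma(k)$. Hence \eqref{eqn:RS} and dominated
convergence yield
\[
  \int_{|t|\leq\sqrt k}\frac{|L(1/2+it,\sym^2f)\,\zeta(1/2+it)|}
  {k^{1/2}L(1,\sym^2f)(1+|t|)^{50}}\,\dd t
  \ll\int_{\mathbb R}\frac{|\mu_f(\mathcal E_{1/2+it})|}{(1+|t|)^{50}}\,\dd t=o(1),
\]
uniformly in $f\in H_k$. By \eqref{eqn:weak} and Lemma \ref{lem:short}, the same
integral over $|t|>\sqrt k$ is $O(1/k)$. This proves Theorem \ref{thm:Eis}.

\end{document}
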